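\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\FF}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakH}{\mathfrak{H}}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Symp}{Sp}

\begin{document}

\title{The large gonality problem for curves over finite fields}
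\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over every finite field and for every $g$, there is a curve of genus $g$ whose geometric gonality is at least $cg$, where $c>0$ is an absolute constant. The examples come from congruence covers of complete intersection curves in Siegel modular varieties. In odd characteristic, we determine the least ratio of gonality to degree in such a tower, up to a factor which tends to $1$ with the degrees of the defining equations.
\end{abstract}

\maketitle

\section{Introduction}

By the \emph{large gonality problem} for curves over finite fields, we mean the problem of finding the order of magnitude, uniformly in $q$ and $g$, of the largest gonality of a curve of genus $g$ over $\FF_q$. Here we show that this order of magnitude is $g$. The upper bound is classical. The gonality is at most $(g+3)/2$ over $\Fbar_q$ by Brill--Noether theory, and at most $g+1$ over $\FF_q$ by a theorem of F.K.~Schmidt (see \cite{fgh} for a refinement). A general curve attains the Brill--Noether bound, but this says nothing about curves over a field which stays fixed as $g$ grows.

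The usual lower bound for the gonality of a curve $C$ over $\FF_q$ is $\#C(\FF_q)/(q+1)$. For the curves with many points constructed in \cite{ehkpwz}, this is at least $c_q g$ for some $c_q>0$. However, the Drinfeld--Vl\u{a}du\c{t} bound \cite{dv} prevents this method from giving a constant larger than $q^{-1/2}$.

In characteristic $0$, towers of curves of large gonality are obtained from a spectral gap through the inequality of Li--Yau. In this way Abramovich \cite{abramovich} bounded the gonality of a modular curve below by a constant times its index, and Ellenberg--Hall--Kowalski \cite{ehk} treated any family of covers whose Schreier graphs are expanders. These bounds do not pass to characteristic $p$, because gonality can drop under reduction; an analogue is requested in \cite[\S 6.4]{ehk}. Cornelissen--Kato--Kool \cite{ckk} gave one for degenerating curves over nonarchimedean fields. Over $\Fbar_p$, Poonen \cite{poonen-gonality} bounded the gonality of a modular curve of level prime to $p$ below by a constant (depending on $p$) times the square root of its index, and predicted a linear bound with a constant independent of $p$.

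Our conventions are as follows. Curves are smooth, projective, and geometrically connected. For $C$ a curve over a field $k$, we write $\gon(C)$ for its \emph{geometric} gonality, the least degree of a nonconstant rational function on $C_{\overline{k}}$. This is a lower bound for the gonality over $k$. Our first result is proved in \S\ref{sec:every genus}.

\begin{theorem} \label{T:every genus}
There is an absolute constant $c>0$ such that for every finite field $\FF_q$ and every $g \geq 0$, some curve $C$ of genus $g$ over $\FF_q$ satisfies $\gon(C) \geq cg$.
\end{theorem}

This rests on a gonality bound for certain towers, which is uniform in the characteristic. Fix integers $n \geq 4$ and $N \geq 3$, and put $D = n(n+1)/2$. Let $\calA_N$ be the moduli scheme over $\ZZ[1/N]$ of principally polarized abelian varieties of dimension $n$ with full level $N$ structure, let $\omega$ be its Hodge line bundle, and let $\calA_N^*$ be its minimal compactification (see \S\ref{sec:hodge}). Fix a projective embedding of $\calA_N^*$ over $\ZZ[1/N]$ for which $\calO(1)$ restricts to a power $\omega^h$ of $\omega$.

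Let $k$ be a field in which $N$ is invertible. Given homogeneous polynomials $f_1,\dots,f_{D-1}$ of positive degrees over $k$, let
\[
Y \supset S \supset C
\]
be the closed subschemes of $\calA^*_{N,k}$ cut out by the first $D-3$, $D-2$, and $D-1$ of them. We call $(f_1,\dots,f_{D-1})$ a \emph{flag} if $Y$ is contained in $\calA_{N,k}$ and $Y,S,C$ are smooth of pure dimensions $3,2,1$. The \emph{weights} of the flag are the integers $w_j = h \deg f_j$, and we put $w = \min\{w_{D-2}, w_{D-1}\}$. For $M$ a multiple of $N$ which is invertible in $k$, we write $Y_M, S_M, C_M$ for the inverse images of $Y,S,C$ in $\calA_{M,k}$. When $k$ has characteristic $p$, we impose the condition
\begin{equation} \label{eq:weights}
w_j \geq 4, \qquad p w_j \geq 2(n+1+3h+w_1+\cdots+w_{j-1}) \qquad (j = D-2, D-1).
\end{equation}
The second inequality holds for any given weights if $p$ is large, and for all $p$ at once if the weights grow quickly enough. Our second result is proved in \S\ref{sec:covers}.

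\begin{theorem} \label{T:towers}
Let $p \nmid N$ be an odd prime, and take any flag over $\Fbar_p$ satisfying \eqref{eq:weights}. Let $M$ be a multiple of $N$ prime to $p$. Then $C_M$ is connected, and the following statements hold.
\begin{enumerate}
\item[(a)]
We have $\gon(C_M) \geq \frac{1}{2}\left(1 - \frac{1}{w}\right) \deg(\omega|_{C_M})$.
\item[(b)]
If $8 \mid M$, then $\gon(C_M) \leq \frac{1}{2} \deg(\omega|_{C_M})$.
\end{enumerate}
\end{theorem}

Both $\deg(\omega|_{C_M})$ and the Euler characteristic of $C_M$ are proportional to the degree of $C_M \to C$, so the gonality grows linearly with the degree and with the genus.

Theorem~\ref{T:towers} can also be read as a nearly exact Bogomolov property. Put $K = \Fbar_p(C)$, and define the \emph{height} of a nonconstant element $f$ of a finite extension $K'/K$ as $[K':\Fbar_p(f)]/[K':K]$.

\begin{cor}
With hypotheses as in Theorem~\ref{T:towers}, let $K_\infty$ be the extension of $K$ generated by the prime-to-$p$ torsion of the universal abelian variety. Then the infimum of the heights of the nonconstant elements of $K_\infty$ lies between $\frac12(1-\frac1w)\deg(\omega|_C)$ and $\frac12 \deg(\omega|_C)$.
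\end{cor}

The proofs run as follows. In place of a spectral gap, we use a property of the threefolds $Y_M$ which survives reduction modulo $p$: they carry no effective divisors of small degree. Indeed, $Y_M$ has Picard number $1$ by Borel's stability theorem \cite{borel}, and Deligne's theorem on central extensions \cite{deligne} implies that $\omega$ is divisible by at most $2$, however large $M$ may be. (For the complex varieties $\calA_M$ themselves, with $4 \nmid M$, the exact divisibility was computed by Putman \cite{putman}.)

We then transfer this property from $Y_M$ to $S_M$, and from $S_M$ to $C_M$. A pencil of small degree on an ample divisor gives a rank $2$ sheaf violating Bogomolov's inequality, and hence a pencil of small degree on the ambient variety. This is the method by which Lazarsfeld \cite[\S 4]{lazarsfeld} bounded the gonality of a complete intersection in projective space, also starting from a threefold of Picard number $1$. It was developed for divisors in higher dimensions, including in positive characteristic, by Paoletti \cite{paoletti}. We prove a version, based on a theorem of Langer \cite{langer}, whose hypotheses are preserved by \'etale covers. To obtain Theorem~\ref{T:every genus}, we construct finitely many flags over $\ZZ$ which account for all primes, then fill in the missing genera with double covers as in \cite{ehkpwz}.

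We do not prove Poonen's prediction for the classical modular curves, nor a linear bound for an arbitrary curve in $\calA_N$ with large monodromy; the argument needs the curve to be cut out by ample divisors. We have also not computed a value of $c$. The value given by our proof would be very small, and we do not know whether gonality $(\frac12 - o(1))g$ can be attained over a fixed finite field.

\section{Divisibility of the Hodge class}
\label{sec:hodge}

We begin by recalling some facts about Siegel modular varieties from \cite[Chapters~IV and~V]{faltings-chai}. By a full level $N$ structure on $A$ we mean a symplectic isomorphism $(\ZZ/N\ZZ)^n \times \mu_N^n \cong A[N]$. Over $\ZZ[1/N,\zeta_N]$ this is the usual notion, and the following statements descend from there to $\ZZ[1/N]$.
\begin{itemize}
\item
The scheme $\calA_N$ is smooth of relative dimension $D$ over $\ZZ[1/N]$, with relative canonical bundle $\omega^{n+1}$. For $N \mid M$, the map $\calA_M \to \calA_N$ is finite \'etale over $\ZZ[1/M]$.
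\item
We have $\calA_N(\CC) = \Gamma(N) \backslash \frakH_n$, where $\frakH_n$ is the Siegel upper half-space and $\Gamma(N) \subset \Symp_{2n}(\ZZ)$ is the principal congruence subgroup, which acts freely. The bundle $\omega$ is given by the automorphy factor $\det(c\tau+d)$.
\item
The scheme $\calA_N^*$ is projective over $\ZZ[1/N]$ and contains $\calA_N$ as an open subscheme. Some positive power of $\omega$ extends to a very ample line bundle on it. The fibers of the \emph{boundary} $\calA_N^* \setminus \calA_N$ have dimension $D-n$.
\end{itemize}

Since $\frakH_n$ is contractible, we may regard $c_1(\omega)$ as a class $\lambda \in H^2(\Gamma(M), \ZZ)$ for any $M \geq 3$.

\begin{lemma} \label{L:hodge class}
For $M \geq 3$, the quotient of $H^2(\Gamma(M), \ZZ)$ by its torsion subgroup is infinite cyclic. The image of $\lambda$ is either a generator or twice a generator.
\end{lemma}
\begin{proof}
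The group $H^2(\Gamma(M),\ZZ)$ is finitely generated. Borel's theorem \cite{borel}, with the range given in \cite[Theorem~2]{tshishiku}, states that the rational cohomology of a finite-index subgroup of $\Symp_{2n}(\ZZ)$ agrees with the stable cohomology in degrees at most $n-1$. In degree $2$, the latter has dimension $1$. This proves the first assertion.

Let $G$ be the group of pairs $(\gamma, \varphi)$, where $\gamma = \left(\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\right) \in \Symp_{2n}(\ZZ)$ and $\varphi$ is a holomorphic function on $\frakH_n$ with $e^{2\pi i \varphi(\tau)} = \det(c\tau+d)$. This is the inverse image of $\Symp_{2n}(\ZZ)$ in the universal cover of $\Symp_{2n}(\RR)$. It is a central extension of $\Symp_{2n}(\ZZ)$ by $\ZZ$, whose class restricts to $\pm\lambda$ on $\Gamma(M)$. Deligne's theorem \cite{deligne} states that for $n \geq 2$, every finite-index subgroup of $G$ contains the central subgroup $2\ZZ$.

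Suppose that $\lambda = mx + t$ with $m \geq 1$ and $t$ torsion; it suffices to show that $m \mid 2$. If $u \geq 1$ kills $t$, then $t$ is the Bockstein of a homomorphism $\Gamma(M) \to \ZZ/u\ZZ$, and so vanishes on the kernel $\Gamma'$ of this homomorphism. Hence $\lambda$ maps to zero in $H^2(\Gamma', \ZZ/m\ZZ)$, that is, the extension $G/m\ZZ$ splits over $\Gamma'$. The inverse image in $G$ of the image of a splitting is a finite-index subgroup which meets $\ZZ$ in $m\ZZ$. Thus $2\ZZ \subseteq m\ZZ$.
\end{proof}

\section{Threefolds of Picard number 1}
\label{sec:threefolds}

We now carry Lemma~\ref{L:hodge class} over to the threefolds $Y_M$, first over $\CC$ and then over $\Fbar_p$. Observe that the smoothness condition on a flag says exactly that the differentials of the relevant equations on $\calA_{N,k}$ are linearly independent along each of $Y,S,C$.

\begin{lemma} \label{L:lefschetz}
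For a flag over $\CC$ and a multiple $M$ of $N$, the variety $Y_M$ is connected and the map $H^2(\Gamma(M), \ZZ) \to H^2(Y_M(\CC), \ZZ)$ is an isomorphism.
\end{lemma}
\begin{proof}
We use the Lefschetz theorem for quasiprojective varieties \cite[Part~II, \S 5.1]{gm}: if $U$ is a smooth connected locally closed subvariety of a complex projective space and $H$ is a general hyperplane, then $\pi_i(U \cap H) \to \pi_i(U)$ is bijective for $i < \dim(U)-1$.

Let $T$ be the set of tuples $(f_1,\dots,f_{D-3})$ of the given degrees which cut out a smooth threefold disjoint from the boundary. This is a nonempty Zariski open subset of an affine space. Choosing $f_1,\dots,f_{D-3}$ general one after another, and applying the Lefschetz theorem in Veronese embeddings, we find a point of $T$ for which
\begin{equation} \label{eq:homotopy}
\pi_i(Y(\CC)) \to \pi_i(\calA_N(\CC)) \mbox{ is bijective} \qquad (i=0,1,2).
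\end{equation}
The threefolds form a smooth proper family over the connected base $T$, and its total space maps to $\calA_N(\CC)$. By Ehresmann's theorem, \eqref{eq:homotopy} therefore holds at every point of $T$.

The same statement then holds for the covering $Y_M(\CC) \to \calA_M(\CC)$ of this inclusion. Since $\calA_M(\CC)$ is aspherical, that map is also surjective on $\pi_3$, so it induces an isomorphism on $H^2$.
\end{proof}

Given a flag over $\Fbar_p$, let $W$ be the ring of Witt vectors of $\Fbar_p$, and identify an algebraic closure of $W[1/p]$ with $\CC$. Lift each $f_j$ to a homogeneous polynomial over $W$; this lifts $Y,S,C$ to projective $W$-schemes. In each of these, the locus of points which lie on the boundary, or at which the differentials of the equations are dependent, is closed and misses the special fiber. It is therefore empty. Pulling back to $\calA_M$, we obtain smooth projective lifts of $Y_M, S_M, C_M$ over $W$. Their geometric generic fibers $Y_{M,\CC}, S_{M,\CC}, C_{M,\CC}$ come from a flag over $\CC$.

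We write $\equiv$ for numerical equivalence and $\Num$ for the group of line bundles modulo $\equiv$.

\begin{lemma} \label{L:picard}
Take a flag over $\Fbar_p$, and let $M$ be a multiple of $N$ prime to $p$. Then $Y_M, S_M, C_M$ are connected, and $\Num(Y_M)$ is generated by a line bundle $P$ with $\omega \equiv mP$ for some positive integer $m$. Moreover, the following statements hold.
\begin{enumerate}
\item[(a)] The prime-to-$p$ part of $m$ divides $2$.
\item[(b)] The intersection number $(\omega^3 \cdot Y_M)$ is divisible by $m^3$.
\item[(c)] If $p>2$, then $m \mid 2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{L:lefschetz}, $Y_{M,\CC}$ is connected, and hence so is its smooth proper specialization $Y_M$. An ample divisor on a smooth connected projective variety of dimension at least $2$ is connected, so $S_M$ and $C_M$ are connected too.

For each prime $\ell \neq p$, smooth proper base change and Lemma~\ref{L:lefschetz} give an isomorphism
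\[
H^2(Y_M, \ZZ_\ell(1)) \cong H^2(\Gamma(M), \ZZ) \otimes \ZZ_\ell
\]
taking $c_1(\omega)$ to $\lambda$. By Lemma~\ref{L:hodge class} this module has rank $1$. As $\omega$ is ample on $Y_M$, it follows that $\Num(Y_M) \cong \ZZ$, which gives $P$ and $m$. Pairing with $c_1(\omega)^2$ is a nonzero functional on this module, so its kernel is the torsion submodule. Thus $c_1(\omega) - m c_1(P)$ is torsion, and (a) follows from Lemma~\ref{L:hodge class}. Part (b) holds because $(P^3 \cdot Y_M)$ is an integer.

For (c), we use a theorem of Raynaud \cite[Th\'eor\`eme~4.1.2]{raynaud}, in the form given in \cite[Theorem~1.4]{elsenhans-jahnel}. It concerns a smooth proper scheme over a discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field and ramification index less than $p-1$, and states that the specialization map between the Picard groups of the geometric fibers has torsion-free cokernel. For $p>2$, this applies over $W$.

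The bundle $\omega \otimes P^{-m}$ is numerically trivial, so some power of it lies in $\Pic^0(Y_M)$. Over $\Fbar_p$ the latter is a torsion group. Hence some positive power of $P$ is isomorphic to a power of $\omega$, and so $P$ is itself the specialization of a line bundle $P'$ on $Y_{M,\CC}$. Specialization preserves intersection numbers, so as before $c_1(\omega) - mc_1(P')$ is torsion in $H^2(Y_{M,\CC}(\CC), \ZZ)$. By Lemma~\ref{L:hodge class} and Lemma~\ref{L:lefschetz}, $m \mid 2$.
\end{proof}

\section{Pencils on ample divisors}
\label{sec:pencils}

In this section, we work over any algebraically closed field $k$ of characteristic $p>0$. For $X$ a smooth connected projective variety of dimension $d \geq 1$ and $L$ an ample line bundle on $X$, define
\[
\delta(X, L) = \min \left\{ \frac{(f)_\infty \cdot L^{d-1}}{L^d} : f \in k(X) \setminus k \right\},
\]
where $(f)_\infty$ is the divisor of poles of $f$. If $X$ is a curve, then $\delta(X,L) = \gon(X)/\deg(L)$.

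The following is a variant of the arguments of \cite{lazarsfeld, paoletti}. The treatment of Frobenius follows a standard pattern; compare \cite{shepherd-barron}.

\begin{lemma} \label{L:pencils}
Let $X, L$ be as above with $d \geq 2$. Let $Z \subset X$ be a smooth connected divisor with $Z \equiv aL$ for some $a \geq 4$. Suppose that for some integers $\kappa, t$,
\begin{equation} \label{eq:cotangent}
K_X \equiv \kappa L, \qquad \Omega^{d-1}_X \otimes L^{t} \mbox{ is globally generated}, \qquad \kappa + t \leq \frac{pa}{2}.
\end{equation}
If $\delta(X,L) \geq x$ for some $x \in (0, \frac12]$, then
\[
\delta(Z, L|_Z) \geq x \left(1 - \frac{x}{a} \right).
\]
\end{lemma}
\begin{proof}
Suppose to the contrary that some nonconstant $f \in k(Z)$ has polar divisor $B$ with
\begin{equation} \label{eq:small pencil}
y := \frac{B \cdot L^{d-2}}{aL^d} < x\left(1 - \frac{x}{a}\right).
\end{equation}
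Since $y < \frac12$ and $a \geq 4$, we have
\begin{equation} \label{eq:discriminant}
a^2 - 4ay > a^2/2.
\end{equation}

Let $s_0, s_1$ be the sections $1,f$ of $\calO_Z(B)$, and let $E$ be the kernel of the map $\calO_X^{\oplus 2} \to \calO_Z(B)$ which they define. The image of this map has no associated points of codimension greater than $1$ in $X$, so $E$ is reflexive of rank $2$. The cokernel is supported on the common zeros of $s_0$ and $s_1$, which have codimension at least $3$ in $X$. In degrees at most $2$, we thus have
\[
\ch(E) = 2 - \ch(\calO_Z(B)) = 2 - Z - (B - Z^2/2).
\]
Hence $c_1(E) = -Z$ and $c_2(E) \cdot L^{d-2} = ay L^d$. By \eqref{eq:discriminant},
\[
(4c_2(E) - c_1(E)^2) \cdot L^{d-2} < 0.
\]

By \cite[Theorem~3.2]{langer}, this intersection number is nonnegative for any torsion-free sheaf of rank $2$ all of whose Frobenius pullbacks are slope semistable with respect to $L$. There is thus a least $e \geq 0$ such that $E_e = (F^e)^* E$ is not semistable, where $F$ denotes the absolute Frobenius of $X$. Since $F$ is flat, $E_e$ is reflexive and $c_i(E_e) \equiv p^{ei} c_i(E)$. The maximal destabilizing subsheaf of $E_e$ is saturated of rank $1$, and hence invertible. We obtain an exact sequence
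\begin{equation} \label{eq:destabilize}
0 \to \calO_X(-R) \to E_e \to \calI_V(R - p^e Z) \to 0,
\end{equation}
where $R$ is a divisor and $V$ is a closed subscheme of codimension at least $2$. Define $\rho$ by $R \cdot L^{d-1} = p^e \rho L^d$. Since the subsheaf is destabilizing, $\rho < a/2$. By \eqref{eq:destabilize} and the Hodge index inequality $(R^2 \cdot L^{d-2}) L^d \leq (R \cdot L^{d-1})^2$,
\[
p^{2e} ay L^d = c_2(E_e) \cdot L^{d-2} \geq R \cdot (p^e Z - R) \cdot L^{d-2} \geq p^{2e} \rho (a - \rho) L^d.
\]
That is,
\begin{equation} \label{eq:rho}
\rho(a-\rho) \leq ay.
\end{equation}
Together with \eqref{eq:discriminant}, this gives $(a-2\rho)^2 > a^2/2$, and in particular
\begin{equation} \label{eq:gap}
a - 2\rho > a/2.
\end{equation}

Suppose first that $e>0$, so that $E_e = F^* E_{e-1}$ carries a canonical connection. If this connection preserved $\calO_X(-R)$, then by Cartier descent that subsheaf would be the pullback of a destabilizing subsheaf of $E_{e-1}$, contrary to the choice of $e$. The connection therefore induces a nonzero $\calO_X$-linear map $\calO_X(-R) \to \calI_V(R - p^eZ) \otimes \Omega^1_X$, and hence a nonzero map
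\[
\calO_X(p^e Z - 2R) \to \Omega^1_X.
\]
On the other hand, $\Omega^{d-1}_X \otimes L^t \cong T_X \otimes \calO_X(K_X) \otimes L^t$ is globally generated. Dualizing, we see that $\Omega^1_X$ embeds into a direct sum of copies of $\calO_X(K_X) \otimes L^t$. Taking degrees and using \eqref{eq:cotangent} yields
\[
p^e(a - 2\rho) \leq \kappa + t \leq pa/2,
\]
which contradicts \eqref{eq:gap}.

Suppose next that $e=0$. The composition $\calO_X(-R) \to E \to \calO_X^{\oplus 2}$ is given by sections $u_0, u_1$ of $\calO_X(R)$, not both zero, such that $u_0 s_0 + u_1 s_1 = 0$ on $Z$. If these were linearly dependent, we could write $(u_0,u_1) = (c_0 u, c_1 u)$ with $u \neq 0$ and $c_0, c_1 \in k$ not both zero. As $f$ is nonconstant, $c_0s_0 + c_1s_1 \neq 0$; so $u$ would vanish on $Z$, forcing $\rho \geq a$. Hence $u_0/u_1$ is a nonconstant rational function on $X$, whose polar divisor is at most the divisor of $u_1$. It follows that $x \leq \delta(X,L) \leq \rho < a/2$. By \eqref{eq:rho},
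\[
x(a-x) \leq \rho(a-\rho) \leq ay,
\]
which contradicts \eqref{eq:small pencil}.
\end{proof}

\begin{remark} \label{R:etale}
Condition \eqref{eq:cotangent} is preserved by pullback along a finite \'etale map, with the same values of $\kappa$, $t$, and $a$. This is the source of the uniformity in the level.
\end{remark}

\section{Congruence covers}
\label{sec:covers}

We next combine the results of \S\ref{sec:threefolds} and \S\ref{sec:pencils}. In the first lemma, $p$ may equal $2$.

\begin{lemma} \label{L:lower}
Take a flag over $\Fbar_p$ satisfying \eqref{eq:weights}, and define $M$ and $m$ as in Lemma~\ref{L:picard}. For $0 < x \leq \min\{\frac12, \frac1m\}$, we have
\[
\gon(C_M) \geq x\left(1 - \frac{2x}{w}\right) \deg(\omega|_{C_M}).
\]
\end{lemma}
\begin{proof}
Every nonzero effective divisor on $Y_M$ is numerically a positive integer multiple of $P$, so $\delta(Y_M, \omega) \geq 1/m \geq x$.

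By adjunction, the canonical bundles of $Y$ and $S$ are the powers of $\omega$ with exponents
\[
n+1+w_1+\cdots+w_{D-3}, \qquad n+1+w_1+\cdots+w_{D-2}.
\]
On a projective space, $\Omega^{d-1}(d)$ is globally generated, so the same holds on any smooth subvariety. Thus $\Omega^2_Y \otimes \omega^{3h}$ and $\Omega^1_S \otimes \omega^{2h}$ are globally generated. By \eqref{eq:weights} and Remark~\ref{R:etale}, we may apply Lemma~\ref{L:pencils} with $L = \omega$ and
\[
(X,Z,a) = (Y_M, S_M, w_{D-2}), \quad (S_M, C_M, w_{D-1}).
\]
The first application gives $\delta(S_M,\omega) \geq x'$ for $x' = x - x^2/w \in (0,x)$. The second gives
\[
\delta(C_M, \omega) \geq x' - (x')^2/w \geq x - 2x^2/w. \qedhere
\]
\end{proof}

\begin{lemma} \label{L:upper}
Take a flag over $\Fbar_p$, and let $M$ be a common multiple of $8$ and $N$ which is prime to $p$. Then $\gon(C_M) \leq \frac12 \deg(\omega|_{C_M})$.
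\end{lemma}
\begin{proof}
The theta constants with half-integral characteristics have no common zero on $\frakH_n$, and the product of any two of them is a modular form of weight $1$ for Igusa's group $\Gamma(4,8) \supset \Gamma(8)$ \cite[Chapter~V]{igusa}. They therefore define a morphism $\Theta$ from $C_{M,\CC}$ to a projective space with $\Theta^* \calO(2) \cong \omega$. The bundle $\Theta^* \calO(1)$ is globally generated of degree $\frac12 \deg(\omega|_{C_M}) > 0$, so it has at least two independent sections. By semicontinuity, so does its specialization to $C_M$.
\end{proof}

For $p$ odd, Lemma~\ref{L:picard}(c) allows us to take $x = \frac12$ in Lemma~\ref{L:lower}. Together with Lemma~\ref{L:upper}, this proves Theorem~\ref{T:towers}.

\section{Flags over the integers}
\label{sec:flags}

To obtain a constant independent of $p$, we need flags over all prime fields with bounded weights. From now on, take $n=4$ (so $D = 10$), and fix projective embeddings of $\calA_3^*$ and $\calA_5^*$ as in the introduction. We replace \eqref{eq:weights} with the condition
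\begin{equation} \label{eq:weights2}
w_j \geq n+1+3h+w_1+\cdots+w_{j-1} \qquad (j=1,\dots,D-1),
\end{equation}
which implies \eqref{eq:weights} for every $p$.

\begin{lemma} \label{L:bertini}
For $N \in \{3,5\}$ and $p \neq N$ prime, there is a flag over $\FF_p$ satisfying \eqref{eq:weights2}.
\end{lemma}
\begin{proof}
We use the following case of Poonen's Bertini theorem \cite[Theorem~1.2]{poonen-bertini}. Let $U$ be a smooth locally closed subscheme of pure dimension $u$ in a projective space over $\FF_p$, and let $\Sigma$ be a finite set of closed points outside $U$. Then in every sufficiently large degree, there is a hypersurface over $\FF_p$ which avoids $\Sigma$ and whose intersection with $U$ is smooth of pure dimension $u-1$.

Having chosen $f_1,\dots,f_{j-1}$, let $U$ and $U'$ be the subschemes which they cut out in $\calA_{N,\FF_p}$ and in the boundary. Let $\Sigma$ contain one closed point on each irreducible component of $U'$, and choose $f_j$ as above, of degree large enough for \eqref{eq:weights2}. The dimension of $U'$ drops at each step until $U'$ is empty. This happens after at most $D-n+1 = D-3$ steps, so the result is a flag.
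\end{proof}

\begin{lemma} \label{L:finitely many}
There is a finite set of tuples $(N; f_1,\dots,f_{D-1})$, where $N \in \{3,5\}$ and the $f_j$ are homogeneous polynomials over $\ZZ$ satisfying \eqref{eq:weights2}, with the following property. For every prime $p$, some tuple has $N \neq p$ and reduces to a flag over $\FF_p$.
\end{lemma}
\begin{proof}
Given a prime $p$, choose $N \neq p$ and lift the flag of Lemma~\ref{L:bertini} to polynomials over $\ZZ$. They define three projective schemes over $\ZZ[1/N]$. In each one, the locus of points which lie on the boundary, or at which the differentials of the equations are dependent, is closed. Its image in $\Spec \ZZ[1/N]$ is closed and omits $p$, and so is finite. The tuple thus reduces to a flag at $p$ and at all but finitely many other primes. Now take the tuple constructed from $p=2$, together with the tuples constructed from the finitely many primes at which that one fails.
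\end{proof}

\section{Curves of every genus}
\label{sec:every genus}

It remains to prove Theorem~\ref{T:every genus}. We use the following weak form of a result of \cite[\S 3]{ehkpwz}, whose proof we include for convenience.

\begin{lemma} \label{L:double cover}
Let $C$ be a curve of genus $g_0 \geq 2$ over $\FF_p$. For every $g \geq 7g_0$, there is a curve of genus $g$ over $\FF_p$ admitting a map of degree $2$ to $C$.
\end{lemma}
\begin{proof}
Put $r = g - 2g_0 + 1 \geq 4g_0+3$, and let $a_r$ be the number of closed points of degree $r$ on $C$. By \cite[Corollary~5.2.10]{stichtenoth}, we have $a_r \geq 1$ and
\begin{equation} \label{eq:places}
|r a_r - p^r| < (2 + 7g_0) p^{r/2}.
\end{equation}
By Riemann--Hurwitz, it suffices to find a separable double cover whose different has degree $2r$. Being ramified, such a cover is geometrically connected.

If $p=2$, choose a closed point $Q$ of degree $r$. By Riemann--Roch there is a function $f$ with polar divisor $Q$, and we take the cover $y^2 + y = f$.

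If $p>2$, then $p^{r/2} > 2(2+7g_0)$, so \eqref{eq:places} gives $a_r > 3^r/(2r) > 2^r > 2^{2g_0}$. The group $\Pic^0(C)/2\Pic^0(C)$ has order at most $2^{2g_0}$. There are thus distinct closed points $Q, Q'$ of degree $r$, a divisor $B$, and a function $f$ with $\divisor(f) = Q - Q' + 2B$. We take the cover $y^2 = f$.
\end{proof}

\begin{lemma} \label{L:one tuple}
For each tuple in Lemma~\ref{L:finitely many}, there is a constant $c>0$ with the following property. For every prime $p \neq N$ at which the tuple reduces to a flag, and every $g \geq 0$, some curve of genus $g$ over $\FF_p$ has geometric gonality at least $cg$.
\end{lemma}
\begin{proof}
Put
\[
v = (\omega^3 \cdot Y), \qquad b = \deg(\omega|_C), \qquad \kappa = n+1+w_1+\cdots+w_{D-1}.
\]
These positive integers do not depend on $p$, because $Y$ and $C$ vary in smooth projective families over an open subscheme of $\Spec \ZZ$.

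For $j \geq 1$, consider the level $M = N^j$. By Lemma~\ref{L:picard}, $C_{N^j}$ is a curve over $\FF_p$. It is \'etale over $C$ of degree
\[
d_j = [\Gamma(N):\Gamma(N^j)] = N^{36(j-1)},
\]
since $\Symp_8$ has dimension $36$. By adjunction, its genus is $g_j = 1 + \kappa b d_j/2$. In particular,
\begin{equation} \label{eq:genera}
2 \leq g_j \leq \kappa b d_j, \qquad g_j < g_{j+1} \leq N^{36} g_j.
\end{equation}

Define $m$ as in Lemma~\ref{L:picard} for this level. By part (b) of that lemma, $m^3$ divides $d_j v$. As $d_j$ is prime to $p$, the $p$-part of $m$ is at most $v$; so by part (a), $m \leq 2v$. We may thus take $x = 1/(2v)$ in Lemma~\ref{L:lower}. Since $2x/w \leq 1/4$, this gives
\begin{equation} \label{eq:tower bound}
\gon(C_{N^j}) \geq \frac{3 b d_j}{8v} \geq \frac{3 g_j}{8 \kappa v}.
\end{equation}

If $g < 7g_1$, then any curve of genus $g$ over $\FF_p$ (for instance a hyperelliptic one) has gonality at least $1 > g/(7g_1)$. Otherwise, let $j$ be the largest index with $7g_j \leq g$, so that $g < 7N^{36} g_j$ by \eqref{eq:genera}. By Lemma~\ref{L:double cover}, there is a double cover $C' \to C_{N^j}$ of genus $g$ over $\FF_p$. The gonality of a curve is at least that of any curve which it dominates \cite[Proposition~A.1(vii)]{poonen-gonality}, so \eqref{eq:tower bound} yields
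\[
\gon(C') \geq \frac{3g}{56 N^{36} \kappa v}.
\]
We may therefore take $c = \min\{1/(7g_1),\, 3/(56 N^{36} \kappa v)\}$.
\end{proof}

Let $c$ be the least of the constants given by Lemma~\ref{L:one tuple} for the finitely many tuples of Lemma~\ref{L:finitely many}. Then Theorem~\ref{T:every genus} holds with this $c$ over every prime field. Since the genus and the geometric gonality are unchanged by extension of the base field, it holds over every finite field.

\end{document}
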